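\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\re{\mathbb{R}}
\newcommand\co{\mathbb{C}}
\newcommand\ff{\mathbb{F}}
\newcommand\af{\mathbb{A}}
\newcommand\pp{\mathbb{P}}
\newcommand\gm{\mathbb{G}_m}
\newcommand\cc{\mathcal{C}}
\newcommand\ct{\mathcal{T}}
\newcommand\cy{\mathcal{Y}}
\newcommand\ck{\mathcal{K}}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\pic{Pic}
\DeclareMathOperator\dv{div}

\begin{document}

\title{Zero-cycles modulo $n$ over higher local fields;
uniform bounds in families}
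\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $CH_0(X)/n$ is finite for every variety $X$ over a local field of arbitrary dimension $d$, provided that $n$ is invertible in the last residue field. For smooth projective $X$ and $d=1$ this is a theorem of Saito and Sato. Moreover, the order of the group is at most $n^c$, where $c$ depends only on $d$ and on the number of variables and the degrees of the equations of $X$. Thus $c$ is independent of the field, of $n$, and of the reduction of $X$. The same statements hold for Suslin homology in degree zero and for zero-cycles with coefficients in Milnor $K$-theory. It follows that the group of zero-cycle classes of degree zero on a smooth projective rationally connected variety over $\co((t_1))\dots((t_d))$ is finite. For Fano varieties its order is bounded in terms of $d$ and the dimension.

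The proof rests on an addition formula for the class of a closed point, considered as a function of its orders of contact with the boundary of a log smooth model.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a projective variety over a field $K$, and let $n>0$.

If $K$ is $p$-adic and $X$ is a smooth curve, then $CH_0(X)/n$ is finite, because the points of the Jacobian form a compact $p$-adic Lie group. The corresponding question in higher dimensions was raised by Colliot-Th\'el\`ene \cite{ct95}. For smooth $X$ and $n$ prime to $p$ it was answered by Saito and Sato \cite{ss}; their hypothesis on a model of $X$ can be removed by means of Gabber's alterations (see \cite{ct11}). They also treated henselian fields with separably closed residue field, such as $\co((t))$.

The problem considered here is whether this ``weak Mordell--Weil theorem'' holds over higher local fields, for instance over
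$$\q_p((t_2))\dots((t_d)),\qquad \ff_q((t_1))\dots((t_d)),\qquad \co((t_1))\dots((t_d)).$$
The \'etale cohomology groups of varieties over these fields with coefficients prime to $p$ are finite. This does not settle the matter, since the cycle map on $CH_0(X)/n$ need not be injective even over a $p$-adic field \cite{ps}.

We give a positive answer for all $d$ and all $X$, with a uniform bound. If $X\subset \pp^N_K$ is given by equations of degree at most $\delta$, and $n$ is invertible in the last residue field of $K$, then
$$\#\, CH_0(X)/n\ \le\ n^{c(N,\delta,d)};$$
see Theorem \ref{tmain} and Corollary \ref{cchow}. The last residue field may be finite, algebraically closed, or $\re$. We prove nothing about $CH_0(X)/p$ over $\q_p$.

The closest earlier work is that of Kerz, Esnault, and Wittenberg \cite{kew}. They compare one-cycles modulo $n$ on a regular model with a motivic cohomology group of its special fibre, for general perfect residue fields, and their applications include finiteness statements over certain two-dimensional local fields. This comparison was developed further by Binda and Krishna \cite{bk}. In order to repeat it along a tower of residue fields one needs zero-cycles with coefficients in Milnor $K$-theory; these were treated by L\"uders \cite{lu} in the case of good reduction. To our knowledge, finiteness for arbitrary $X$ was open for $d\ge 3$, and the uniform bound is new already for $d=1$. We take from \cite{kew} the device of lifting points of the special fibre to transversal curves. The rigidity argument that justifies it is the one of Suslin and Voevodsky \cite{sv}.

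Our induction is carried out for the Suslin homology $h_0(U)$ of all varieties $U$ at once. This has two advantages. Coefficients in Milnor $K$-theory are absorbed into factors $\gm$, and $U$ can be stratified at will, so that only a neighbourhood of its generic point matters. After an alteration we may therefore assume that $U$ has a log smooth model.

A closed point of $U$ then has a {\it type} $m$, which is the vector of its orders of contact with the boundary and with the special fibre. It also has {\it leading coefficients}, which form a point $\tau$ of a variety $T$ over the residue field. We show that the class of the point modulo a prime $\ell$ equals $\theta_m(\tau)$ for a homomorphism $\theta_m:h_0(T)\to h_0(U)/\ell$. There are infinitely many types, but
$$\theta_{m+m'}=\theta_m+\theta_{m'}\circ\iota_m$$
for a certain change of signs $\iota_m$. Hence the number of types needed to generate everything is bounded in terms of the rank of a lattice. This rank is bounded in a family, whereas the number of components in a regular model is unbounded even for elliptic curves.

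The paper is arranged as follows. In \S\ref{sprel} we recall Suslin homology and reduce to log smooth families. In \S\ref{slift}, which does not use logarithmic geometry, we construct the lifting homomorphisms. The addition formula is proved in \S\ref{stypes}. The main results are deduced in \S\ref{smain}, and \S\ref{ssupl} discusses the necessity of the hypotheses.

\begin{notat}
All schemes are separated. A {\it variety} is a scheme of finite type over a field, and a {\it curve} is an integral variety of dimension $1$.

A {\it family} is a morphism $U\to S$ of schemes of finite type over $\z$. For a field $K$ and $b\in S(K)$ we write $U_b$ for the fibre. Every $K$-variety has this form. If $R$ is a domain and $b\in S(R)$, then $U_b$ means the fibre over the fraction field of $R$.

If $L/K$ is finite and $y\in U(L)$, then $[y]$ is the push-forward of the fundamental cycle of $\spe L$ to the $K$-variety $U$.

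The letter $\ell$ denotes a prime. We write {\it snc} for ``strict normal crossings'' and {\it dvr} for ``discrete valuation ring''. If $R$ is an excellent henselian dvr and $L$ is a finite extension of its fraction field, then $O_L$ is the normalization of $R$ in $L$. It is finite over $R$, and is again an excellent henselian dvr.
\end{notat}

\section{Preliminaries on Suslin homology and toroidal families}\label{sprel}

The groups $h_0$ are defined in \S\ref{ssus}. In \S\ref{stor} we put log smoothness into a form that can be used in coordinates, and state Gabber's theorem. In \S\ref{sred} we show that it suffices to bound $h_0/\ell$ in toroidal families.

\subsection{Suslin homology in degree zero: reminder}\label{ssus}

For a regular curve $C$ we denote its regular compactification by $\bar C$. The points of $\bar C\setminus C$ are its {\it points at infinity}.

\begin{defi}
Let $U$ be a $K$-variety. The group $h_0(U)$ is the quotient of the group of zero-cycles on $U$ by the cycles $\varphi_*\dv(f)$. Here $\varphi:C\to U$ is a morphism from a regular curve, and $f\in K(C)^*$ takes the value $1$ at all points at infinity.

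We put $r_\ell(U)=\dim_{\ff_\ell}h_0(U)/\ell$.
\end{defi}

This is the zeroth homology group of \cite{sv} (see \cite{sch}), but we will only use the presentation above. The group $CH_0(U)$ is a quotient of $h_0(U)$, and the two coincide if $U$ is proper.

\begin{pr}\label{pbasic}
1. The group $h_0(U)$ is covariant in $U$ and depends only on $U_{red}$. If $U$ is a variety over a finite extension $K'$ of $K$, then $h_0(U)$ is the same over $K'$ and over $K$.

2. If $U$ is the union of finitely many locally closed $U_i$, then $\bigoplus h_0(U_i)\to h_0(U)$ is surjective.

3. If $V'\to V$ is finite flat of degree prime to $\ell$, then $h_0(V')/\ell\to h_0(V)/\ell$ is surjective.

4. Let $C$ be a regular curve, and let $\partial=\bar C\setminus C$ be reduced. Denote by $\pic(\bar C,\partial)$ the group of line bundles on $\bar C$ trivialized on $\partial$. Then the map from divisors on $C$ to $h_0(C)$ factors through $\pic(\bar C,\partial)$.
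\end{pr}
\begin{proof}
Assertions 1 and 2 follow from the definition.

3. Every closed point of $V$ has a preimage whose residue degree is prime to $\ell$.

4. The group $\pic(\bar C,\partial)$ is the quotient of the group of divisors on $C$ by the divisors of functions equal to $1$ on $\partial$.
\end{proof}

\subsection{Toroidal families and their charts}\label{stor}

\begin{defi}\label{dtor}
1. A {\it toroidal family} is a projective morphism $f:X\to S$ of connected regular schemes of finite type over $\z$, together with snc divisors $Z\subset X$ and $W\subset S$, such that $f^{-1}(W)\subset Z$ and $(X,Z)\to (S,W)$ is log smooth in the sense of \cite{ka}.

2. A {\it chart} consists of affine open subschemes $X^\circ\subset X$ and $S^\circ\subset S$ with $f(X^\circ)\subset S^\circ$, equations $t_1,\dots,t_r$ of the irreducible components of $Z\cap X^\circ$, and equations $s_1,\dots,s_a$ of those of $W\cap S^\circ$. We allow $r=0$ and $a=0$. On $X^\circ$ we have
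\begin{equation}\label{emon}
s_j=\varepsilon_j\prod_{i=1}^r t_i^{A_{ji}}\qquad (1\le j\le a)
\end{equation}
for some units $\varepsilon_j$ and integers $A_{ji}\ge 0$.

3. The {\it centre} of the chart is the subscheme $t_1=\dots=t_r=0$ of $X^\circ$.
\end{defi}

The scheme $X$ is covered by the centres of finitely many charts. Indeed, take finitely many charts that cover $X$, and remove from each of them the components of $Z$ in all possible combinations.

The next lemma is a form of Olsson's criterion for log smoothness \cite{ol}.

\begin{lem}\label{lsm}
Fix a chart. Let $B$ be a noetherian $S^\circ$-scheme with functions $\mu_1,\dots,\mu_r$ and units $\eta_1,\dots,\eta_a$ such that $s_j=\eta_j\prod_i\mu_i^{A_{ji}}$. Let $u_1,\dots,u_r$ be the coordinates on $\gm^r$. Then the closed subscheme of $(B\times_{S^\circ}X^\circ)\times\gm^r$ given by
\begin{equation}\label{esm}
t_i=u_i\mu_i\quad (1\le i\le r),\qquad \varepsilon_j\prod_i u_i^{A_{ji}}=\eta_j\quad (1\le j\le a)
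\end{equation}
is smooth over $B$.
\end{lem}
\begin{proof}
We check the infinitesimal criterion. Let $P$ be an affine $B$-scheme, let $P_0\subset P$ be defined by an ideal of square zero, and let $(x,u)$ be a solution of (\ref{esm}) on $P_0$.

Give $P$ and $P_0$ the fine log structures associated with the map $\mathbb N^r\to\mathcal O$ that sends the $i$-th generator $e_i$ to $\mu_i$. The rule $s_j\mapsto \eta_j\prod e_i^{A_{ji}}$ makes $P\to S^\circ$ a morphism of log schemes. The rule $t_i\mapsto u_ie_i$ does the same for $x:P_0\to X^\circ$. These two morphisms are compatible by (\ref{emon}) and (\ref{esm}).

By log smoothness, $x$ extends (at least \'etale locally on $P$, which suffices) to a log morphism $\tilde x:P\to X^\circ$ over $S^\circ$. The log structure of $P$ is integral, and its quotient by the units is the same as for $P_0$. So $\tilde x$ sends $t_i$ to $\tilde u_ie_i$ for a unique unit $\tilde u_i$, and $\tilde u_i$ lifts $u_i$. Comparing the two images of $s_j$ and cancelling $\prod e_i^{A_{ji}}$, we see that $(\tilde x,\tilde u)$ satisfies (\ref{esm}).
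\end{proof}

We will use the following case of Theorem 3.5 of \cite{it}.

\begin{theo}[Gabber, Illusie--Temkin]\label{tgab}
Let $q$ be a prime. Let $\bar X\to\bar S$ be a dominant morphism of integral schemes that are projective (but not necessarily flat) over $\z[1/q]$, and let $F\subsetneq \bar X$ be closed. Then there exist a toroidal family $(X,Z)\to(S',W)$ and compatible projective, surjective, generically finite morphisms $\alpha:X\to\bar X$ and $S'\to\bar S$ of degrees prime to $q$, such that $\alpha^{-1}(F)\subset Z$.
\end{theo}

\subsection{Bounded classes; reduction to toroidal families}\label{sred}

\begin{defi}
1. By a {\it class} we mean a class $\ck$ of pairs $(R,\ell)$, where $R$ is a field or an excellent henselian dvr, and $\ell$ is a prime invertible in $R$. We require $\ck$ to be stable under replacing $R$ by its normalization in a finite extension of its fraction field $K$.

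2. We call $\ck$ {\it bounded} if for every family $U\to S$ there is a constant $c$ such that $r_\ell(U_b)\le c$ for all $(R,\ell)\in\ck$ and $b\in S(K)$.
\end{defi}

\begin{pr}\label{pred}
Suppose that for every toroidal family $(X,Z)\to(S',W)$ the numbers $r_\ell((X\setminus Z)_b)$ are bounded for $(R,\ell)\in\ck$ and $b\in S'(R)$. Then $\ck$ is bounded.
\end{pr}
\begin{proof}
We treat a family $U\to S$ by induction on $\dim U$. By Proposition \ref{pbasic}(1,2) we may assume that $U$ and $S$ are integral and affine, and that $U\to S$ is dominant. Extend this morphism to a morphism $\bar X\to\bar S$ of integral compactifications that are projective over $\z$.

Let $q$ be a prime that is non-zero in the function field of $S$. Invert $q$ and apply Theorem \ref{tgab} with $F=\bar X\setminus U$. Denote the degrees of $\alpha$ and of $S'\to \bar S$ by $N_q$ and $N'_q$. The scheme $U'=X\setminus Z$ maps to $U$. Choose a dense open $V\subset U[1/q]$ with the following properties:

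(i) $\alpha^{-1}(V)$ is contained in $U'$ and is finite flat over $V$;

(ii) $V$ maps into an open subscheme of $S[1/q]$ over which $S'$ is finite flat.

Consider $(R,\ell)\in\ck$ such that
\begin{equation}\label{eq}
q\in R^*\quad\text{and}\quad \ell\nmid N_q.
\end{equation}
Let $b\in S(K)$ be a point with $V_b\ne\varnothing$. There are at most $N_q'$ points $b'$ of $S'$ above $b$, and each of them is defined over a finite extension $K'$ of $K$. Since $S'$ is proper over $\z[1/q]$, the point $b'$ extends to the normalization of $R$ in $K'$. By Proposition \ref{pbasic}(1,3), the image of $h_0(V_b)/\ell$ in $h_0(U_b)/\ell$ lies in the sum of the images of the groups $h_0(U'_{b'})/\ell$. Hence
$$r_\ell(U_b)\le r_\ell((U\setminus V)_b)+\sum_{b'}r_\ell(U'_{b'}).$$
If $V_b$ is empty, this holds without the sum. The first term is bounded by induction, and the sum is bounded by our hypothesis. So we have a bound for all pairs satisfying (\ref{eq}).

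It remains to see that finitely many $q$ suffice. Take two distinct admissible primes $q_1,q_2$. One of them is invertible in the local ring $R$, so they cover all pairs with $\ell\nmid N_{q_1}N_{q_2}$. For each of the finitely many remaining $\ell$ we take $q=\ell$. This choice is admissible unless $\ell=0$ on $S$, and in that case $S(K)$ is empty.
\end{proof}

\section{Lifting zero-cycles from the special fibre}\label{slift}

In \S\ref{srig} we prove that a divisor on an arithmetic surface vanishes in $h_0/\ell$ if it is principal on the special fibre in a suitable sense. In \S\ref{stheta} we deduce that transversal lifting of points defines a homomorphism on Suslin homology.

In this section and the next one, $R$ is an excellent henselian dvr with uniformizer $\pi$, fraction field $K$, and residue field $k$. The prime $\ell$ is invertible in $R$. We do not assume $k$ to be perfect.

\subsection{Rigidity for arithmetic surfaces}\label{srig}

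Let $\ct$ be of finite type over $R$, and let $x$ be a closed point of its special fibre. A {\it branch} through $x$ is the spectrum of a quotient of $\mathcal O_{\ct,x}$ that is a dvr in which $\pi\neq 0$. Such a quotient is a localization of a quasi-finite $R$-algebra at a prime above $\pi$. As $R$ is henselian, it is finite over $R$. Thus a branch is a closed subscheme of $\ct$ of the form $\spe O_L$.

\begin{lem}\label{lrig}
Let $\cc$ be an integral regular scheme of finite type over $R$. Assume that $\cc_K$ is a curve and that the reduced special fibre $E$ is an snc divisor. Let $D$ be a $\z$-linear combination of branches on $\cc$.

Suppose that the Cartier divisor $D|_E$ is the divisor of an invertible rational function $g$ on $E$, and that $g$ takes the value $1$ at every point at infinity of every component of $E$. Then $D_K=0$ in $h_0(\cc_K)/\ell$.
\end{lem}
\begin{proof}
We use Nagata's compactification, resolution for excellent surfaces \cite{li}, and embedded resolution of curves on them. They give an open embedding of $\cc$ into an integral regular proper $R$-scheme $\bar\cc$ such that $\bar E=\bar\cc\setminus \cc_K$ is an snc divisor. Let $H\subset\bar E$ be the union of the components that dominate $\spe R$. It does not meet $\cc$. The support of $D$ is finite over $R$, so it is closed in $\bar\cc$. Hence $D$ defines an element of $\pic(\bar\cc,H)$.

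Extend $g$ by $1$ to the remaining components of $\bar E$. At a point of $\bar E\setminus\cc$, the function $g$ has the value $1$ on each component through this point. Since the crossings are normal, $g$ is a unit of $\mathcal O_{\bar E}$ there. Therefore $D|_{\bar E}=\dv(g)$ and $g|_H=1$. This means that $D$ maps to zero in $\pic(\bar E,H)$.

Now we argue as in \cite{sv}. Let $j$ be the embedding of the complement of $H$. The group $\pic(\bar\cc,H)$ is the first \'etale cohomology group of the sheaf of units that are equal to $1$ on $H$. The $\ell$-th power map is surjective on this sheaf, with kernel $j_!\mu_\ell$. So we get an injection
$$\pic(\bar\cc,H)/\ell\hookrightarrow H^2(\bar\cc,j_!\mu_\ell),$$
which is compatible with its analogue for $\bar E$. The proper $R$-schemes $\bar\cc$ and $\bar E$ have the same reduced special fibre. By proper base change, $H^2(\bar\cc,j_!\mu_\ell)\cong H^2(\bar E,j_!\mu_\ell)$. Hence $D$ is divisible by $\ell$ in $\pic(\bar\cc,H)$. Restrict to the generic fibre and apply Proposition \ref{pbasic}(4).
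\end{proof}

Below we will construct surfaces that are only known to be regular along a connected special fibre. It is understood that we then pass to the connected component of the regular locus containing this fibre. The regular locus is open because $R$ is excellent.

\subsection{The lifting homomorphism}\label{stheta}

\begin{pr}\label{plift}
Let $\ct$ be a regular affine scheme of finite type over $R$. Let $z$ be a function on $\ct$ whose zero scheme $T$ is a regular divisor, equal to the reduced special fibre. Let $\varphi:\ct_K\to U$ be a morphism of $K$-varieties.

Then there is a homomorphism $\theta:h_0(T)\to h_0(U)/\ell$ with the following property. Let $L/K$ be finite, and let $y:\spe O_L\to\ct$ be an $R$-morphism such that $y^*z$ is a uniformizer. Denote by $\bar y$ and $y_L$ its restrictions to the closed and the generic point. Then
\begin{equation}\label{etheta}
\theta[\bar y]=[\varphi(y_L)].
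\end{equation}
\end{pr}
\begin{proof}
By a {\it lift} of a closed point $x\in T$ we mean a branch through $x$ on which $z$ is a uniformizer. Lifts correspond to ideals $(h_1,\dots,h_e)\subset\mathcal O_{\ct,x}$ such that $z,h_1,\dots,h_e$ is a regular system of parameters. In particular, they exist.

1. {\it The class $[\varphi(y_L)]\in h_0(U)/\ell$ is the same for all lifts $y$ of $x$.}

Let $y\ne y'$ be lifts, with ideals $J=(h_1,\dots,h_e)$ and $J'$. Reorder the $h_i$ so that $h_1$ has the least valuation in $\mathcal O_{\ct,x}/J'$. After subtracting multiples of $h_1$, we may assume that $h_2,\dots,h_e\in J'$. Near $x$ these functions define a regular surface $\cc$ with parameters $z,h_1$, and $\cc$ contains both lifts. The divisor $y-y'$ restricts to $x-x=0$ on the curve $z=0$. So Lemma \ref{lrig} applies with $g=1$.

We obtain a homomorphism $\theta$ on the group of zero-cycles on $T$. In the same way we obtain homomorphisms $\theta^N$ on zero-cycles on $T\times\af^N$; here we use $\ct\times\af^N$ and the composite of $\varphi$ with the projection.

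2. {\it Let $C\subset T$ be a closed regular curve, and let $f\in k(C)^*$ be equal to $1$ at infinity. Then $\theta(\dv f)=0$; the same holds for $\theta^N$.}

Let $\ct=\spe Q$, and let $I\subset Q$ be the ideal of $C$. The $Q/I$-module $I/(I^2+zQ)$ is the conormal module of $C$ in $T$, so it is projective. By \cite[Tag 07M5]{st} there is an \'etale map $Q\to Q'$ with $Q/I\cong Q'/IQ'$ such that this module lifts to a finite projective $Q'$-module $M$. Lift the surjection $M\to IQ'/(I^2Q'+zQ')$ to a map $M\to IQ'$, and let $J$ be its image.

By Nakayama's lemma, $J+zQ'=IQ'$ in a neighbourhood of $C$. Moreover, at each point of $C$ the function $z$ and the image of a local basis of $M$ form a part of a regular system of parameters. Hence near $C$ the ideal $J$ defines a regular surface $\cc$ with reduced special fibre $C$.

For each $x$ in the support of $\dv f$ choose a lift $y_x$ in $\cc$. It is finite over $R$, has residue field $k(x)$, and has uniformizer $z$. So it maps isomorphically onto a lift of $x$ in $\ct$. Now apply Lemma \ref{lrig} to $D=\sum \operatorname{ord}_x(f)\,y_x$ and $g=f$. The argument applies equally to $\ct\times\af^N$.

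3. {\it The map $\theta^N$ is the composite of $\theta$ with the push-forward to $T$.}

By induction it suffices to treat $N=1$. Let $x'\in T\times\af^1$ be a closed point above $x\in T$. It is given by a monic irreducible polynomial $P(\lambda)$ over $k(x)$, of degree $\nu=[k(x'):k(x)]$. Step 2 for the curve $x\times\af^1$ and the function $P(\lambda)/\lambda^\nu$ gives $\theta^1(x')=\nu\,\theta^1(x,0)$. A lift of $x$ in $\ct\times\{0\}$ is a lift of $(x,0)$. Hence $\theta^1(x')=\nu\,\theta(x)$.

4. {\it Conclusion.}

Let $\psi:C\to T$ and $f$ give a defining relation of $h_0(T)$. If $C$ is proper, then $\psi$ is constant and $\psi_*\dv f=0$. Otherwise $C$ is affine, and $\psi$ factors through a closed embedding into some $T\times\af^N$. Steps 2 and 3 give $\theta(\psi_*\dv f)=\theta^N(\dv f)=0$. So $\theta$ factors through $h_0(T)$.

A morphism $y$ as in the statement factors through a closed embedding into some $\ct\times\af^N$, since $O_L$ is finite over $R$. The image is a lift of its closed point. So (\ref{etheta}) follows from step 3.
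\end{proof}

\section{Types of points and the addition formula}\label{stypes}

In \S\ref{smod} we attach a regular $R$-scheme to every possible vector of orders of contact. All these schemes have the same reduced special fibre. In \S\ref{sadd} we compare their lifting homomorphisms.

\subsection{Regular models attached to types}\label{smod}

Fix a toroidal family, a chart for it, and a point $b\in S^\circ(R)$ whose generic point is not in $W$. Put $U=(X\setminus Z)_b$ and $t_0=\pi$. Write
$$b^*s_j=\gamma_j\pi^{\beta_j},\qquad \gamma_j\in R^*.$$

\begin{defi}\label{dtypes}
1. Let $\Lambda$ be the lattice of $m=(m_0,\dots,m_r)\in\z^{r+1}$ such that
$$\sum_{i=1}^rA_{ji}m_i=\beta_jm_0\qquad (1\le j\le a).$$
The elements of $\Lambda$ with all coordinates positive will be called {\it types}. They form a (possibly empty) semigroup $\Lambda^+$.

2. Let $\cy\subset (\spe R\times_{S^\circ}X^\circ)\times\gm^{r+1}$ be given by the equations
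\begin{equation}\label{eunits}
\varepsilon_j\prod_{i=1}^ru_i^{A_{ji}}=\gamma_ju_0^{\beta_j}\qquad (1\le j\le a).
\end{equation}
Let $T\subset\cy$ be the $k$-variety $t_0=\dots=t_r=0$.

3. For types $m,m'$ we define closed subschemes
$$\begin{aligned}
\cy_m&\subset\cy\times\af^1:& t_i&=u_iz^{m_i}&&(0\le i\le r),\\
\cy_{m,m'}&\subset\cy\times\af^2:\quad& t_i&=u_iz^{m_i}w^{m'_i}\quad&&(0\le i\le r).
\end{aligned}$$

4. For $m\in\Lambda$ the substitution $u_i\mapsto(-1)^{m_i}u_i$ preserves (\ref{eunits}). We denote the resulting involutions of $T$ and of $h_0(T)$ by $\iota_m$.
\end{defi}

\begin{pr}\label{pmod}
1. The affine schemes $\cy_m$ and $\cy_{m,m'}$ are regular. The divisor $z=0$ on $\cy_m$ is its reduced special fibre; it is isomorphic to $T$, and $T$ is smooth over $k$. The reduced special fibre of $\cy_{m,m'}$ is the union of the divisors $z=0$ and $w=0$, each of which is isomorphic to $T\times\af^1$.

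2. The projections to $X^\circ$ map the generic fibres of these schemes to $U$. Hence Proposition \ref{plift} gives homomorphisms
$$\theta_m:h_0(T)\to h_0(U)/\ell\qquad (m\in\Lambda^+).$$

3. Let $y$ be a closed point of $U$ with residue field $L$. Suppose that its extension $\spe O_L\to X$ sends the closed point to the centre of the chart. Then $[y]$ lies in the image of $\theta_m$ for some type $m$.
\end{pr}
\begin{proof}
1. Put
$$B=\spe R[u_0^{\pm1},z,w]/(u_0z^{m_0}w^{m_0'}-\pi).$$
The functions $z$ and $w$ are not zero divisors on $B$. Their zero schemes are $\spe k[u_0^{\pm1},w]$ and $\spe k[u_0^{\pm1},z]$, and the complement of these is $\spe K[z^{\pm1},w^{\pm1}]$. So $B$ is regular.

Set $\mu_i=z^{m_i}w^{m'_i}$ and $\eta_j=\gamma_ju_0^{\beta_j}$. Since $m,m'\in\Lambda$, we have $s_j=\eta_j\prod_{i\ge 1}\mu_i^{A_{ji}}$ on $B$. By Lemma \ref{lsm}, the scheme $\cy_{m,m'}$ is smooth over $B$. All $m_i$ and $m_i'$ are positive, so either of the equations $z=0$ and $w=0$ turns the equations of $\cy_{m,m'}$ into $t_0=\dots=t_r=0$. This gives the description of the special fibre.

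The same argument without the variable $w$ applies to $\cy_m$. It also shows that $T$ is smooth over $\spe k[u_0^{\pm1}]$.

2. Where $\pi$ is invertible, so are $z$ and $w$, and hence so are all the $t_i$.

3. Choose a uniformizer $\varpi$ of $O_L$, and write $t_i(y)=u_i\varpi^{m_i}$ with $u_i\in O_L^*$, for $0\le i\le r$. All the $m_i$ are positive. By (\ref{emon}),
$$\gamma_j(u_0\varpi^{m_0})^{\beta_j}=\varepsilon_j(y)\prod_{i=1}^r(u_i\varpi^{m_i})^{A_{ji}}.$$
Taking valuations we get $m\in\Lambda^+$. Dividing by the common power of $\varpi$ we get (\ref{eunits}). Thus $(y,u,\varpi)$ is an $O_L$-point of $\cy_m$ on which $z$ is a uniformizer, and (\ref{etheta}) applies.
\end{proof}

\subsection{The addition formula; a bound for one chart}\label{sadd}

\begin{theo}\label{tadd}
1. For any types $m,m'$ we have $\theta_{m+m'}=\theta_m+\theta_{m'}\circ\iota_m$.

2. The sum of the images of all the $\theta_m$ has dimension at most $(r+2)\,r_\ell(T)$ over $\ff_\ell$.
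\end{theo}
\begin{proof}
1. Let $\tau\in T$ be a closed point. On a neighbourhood of $\tau$ in $\cy$ choose functions $h_1,\dots,h_e$ that restrict to a regular system of parameters of $T$ at $\tau$. Shrink the neighbourhood so that they have no other common zeros on $T$. Let $\cc$ be their zero scheme in the corresponding open part of $\cy_{m,m'}$.

By Proposition \ref{pmod}(1), each of the subschemes $z=0$ and $w=0$ of $\cc$ is an affine line over $k(\tau)$. Each line is regular, has codimension $e+1$ in $\cy_{m,m'}$, and is cut out by $e+1$ equations. Hence $\cc$ is a regular surface along the two lines. Its reduced special fibre $E$ is the coordinate cross $zw=0$ in $\af^2_{k(\tau)}$.

Consider the following three branches on $\cc$:
$$\begin{aligned}
y&:\ z=w &&\text{through the point } (z,w)=(0,0);\\
y'&:\ w=1 &&\text{through the point } (0,1);\\
y''&:\ z=-1\quad &&\text{through the point } (-1,0).
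\end{aligned}$$
Define a rational function $g$ on $E$ by
$$g=\frac{w}{w-1}\ \text{ on } z=0,\qquad g=\frac{z}{z+1}\ \text{ on } w=0.$$
It equals $1$ at both points at infinity. The ratio $g/(z-w)$ restricts to $1/(1-w)$ and to $1/(1+z)$ on the two lines, so it is a unit of $\mathcal O_E$ at the origin. Therefore $(y-y'-y'')|_E=\dv(g)$. By Lemma \ref{lrig}, the class of $y$ in $h_0(U)/\ell$ is the sum of the classes of $y'$ and $y''$.

We compute the three classes by (\ref{etheta}). On $y$ we have $t_i=u_iz^{m_i+m_i'}$, and $z$ is a uniformizer; so its class is $\theta_{m+m'}(\tau)$. On $y'$ we have $t_i=u_iz^{m_i}$, and $z$ is a uniformizer; so its class is $\theta_m(\tau)$. On $y''$ we have $t_i=(-1)^{m_i}u_iw^{m'_i}$, and $w$ is a uniformizer; so its class is $\theta_{m'}(\iota_m\tau)$.

2. We may assume that there is a type $m^0$. Denote the image of $\theta_m$ by $G_m$. By assertion 1, each of the groups $G_m$, $G_{m'}$, $G_{m+m'}$ lies in the sum of the other two.

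Let $v_1,\dots,v_\rho$ be a basis of $\Lambda$, so that $\rho\le r+1$. For large $N$ the vectors $m^i=Nm^0+v_i$ are types. Put $G=G_{m^0}+\dots+G_{m^\rho}$, and let $\Sigma$ be the set of types $m$ with $G_m\subset G$. If two of the types $m,m',m+m'$ belong to $\Sigma$, then so does the third. In particular, $\Sigma$ contains all non-empty sums of the $m^i$.

The vectors $m^0,\dots,m^\rho$ generate the group $\Lambda$. So for any type $m$ there are two such sums $\sigma,\sigma'$ with $m+\sigma=\sigma'$. Hence $\Sigma=\Lambda^+$. Finally, $G$ is a quotient of $(h_0(T)/\ell)^{\rho+1}$.
\end{proof}

\begin{rema}
The signs are visible already for $U=\gm$, with the coordinate $t_1$. Here $h_0(U)=\z\oplus K^*$ by means of the degree and the norm. For a $k$-point $(u_0,u_1)$ of $T=\gm^2$ one finds
$$\theta_m(u_0,u_1)=\big(m_0,\ (-1)^{(m_0-1)m_1}u_1^{m_0}(\pi/u_0)^{m_1}\big)$$
modulo $\ell$, where the $u_i$ are lifted to $R^*$. The addition formula can be checked on this expression directly.
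\end{rema}

\section{Main finiteness results}\label{smain}

In \S\ref{sstep} we prove that boundedness passes from residue fields to fraction fields. In \S\ref{shigh} we start the induction and obtain the theorem for higher local fields. Its consequences for Chow groups are collected in \S\ref{schow}.

\subsection{From the residue field to the fraction field}\label{sstep}

\begin{theo}\label{tstep}
Let $\ck$ be a bounded class of pairs $(k,\ell)$ in which all $k$ are fields. Let $\ck^+$ consist of the pairs $(R,\ell)$ such that $R$ is an excellent henselian dvr with residue field $k$ and $(k,\ell)\in\ck$. Then $\ck^+$ is bounded.
\end{theo}
\begin{proof}
By Proposition \ref{pred} it suffices to bound $r_\ell(U)$ for $U=(X\setminus Z)_b$, where $(X,Z)\to(S,W)$ is a fixed toroidal family and $b\in S(R)$. We may assume that the generic point of $b$ is not in $W$, since otherwise $U$ is empty.

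Fix finitely many charts whose centres cover $X$; they do not depend on $R$, $\ell$, or $b$. As $X\to S$ is proper, a closed point of $U$ with residue field $L$ extends to a morphism $\spe O_L\to X$. The image of the closed point lies in the centre of one of our charts, and then $b\in S^\circ(R)$ for this chart. By Proposition \ref{pmod}(3) and Theorem \ref{tadd}(2),
\begin{equation}\label{ebound}
r_\ell(U)\le\sum (r+2)\,r_\ell(T).
\end{equation}
The sum is taken over the charts for which $b\in S^\circ(R)$ and $\Lambda^+\ne\varnothing$.

It remains to bound $r_\ell(T)$ for a fixed chart. The equations (\ref{eunits}) involve the vector $\beta=(\beta_j)$, which can be arbitrarily large. However, $\Lambda^+\neq\varnothing$ implies that $\beta\in A\q^r\cap\z^a$, where $A=(A_{ji})$. The group $(A\q^r\cap\z^a)/A\z^r$ is finite. So $\beta=\beta^0+A\nu$, where $\nu\in\z^r$ and $\beta^0$ belongs to a finite set that depends only on the chart. The substitution $u_i\mapsto u_iu_0^{\nu_i}$ (for $1\le i\le r$) replaces $\beta$ by $\beta^0$ in (\ref{eunits}).

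For each $\beta^0$ consider the closed subscheme of $X^\circ\times\gm^{r+1}\times\gm^a$ given by
$$t_1=\dots=t_r=0,\qquad \varepsilon_j\prod_{i=1}^ru_i^{A_{ji}}=g_ju_0^{\beta^0_j}\quad(1\le j\le a),$$
where the $g_j$ are the coordinates on $\gm^a$. It is a family over $S^\circ\times\gm^a$. The variety $T$ is isomorphic to its fibre at the reduction of $(b,\gamma_1,\dots,\gamma_a)$ modulo $\pi$. Thus all the varieties $T$ are fibres of finitely many families at $k$-points. Since $\ck$ is bounded, the right hand side of (\ref{ebound}) is bounded.
\end{proof}

\subsection{Higher local fields}\label{shigh}

\begin{defi}
We call a field $K$ {\it $d$-local} if there are fields $K=K_d,K_{d-1},\dots,K_0$ such that $K_0$ is finite, algebraically closed, or $\re$, and each $K_i$ with $i>0$ is the fraction field of an excellent henselian (for example, complete) dvr with residue field $K_{i-1}$.
\end{defi}

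A finite extension of a $d$-local field is $d$-local.

\begin{theo}\label{tmain}
For every family $U\to S$ and every $d\ge0$ there is a constant $c$ with the following property. If $K$ is $d$-local, $b\in S(K)$, and $n>0$ is invertible in $K_0$, then $h_0(U_b)/n$ has order at most $n^c$.
\end{theo}
\begin{proof}
For an abelian group $G$, the order of $G/nn'$ is at most the product of the orders of $G/n$ and $G/n'$. So it suffices to bound $r_\ell(U_b)$ for primes $\ell$ invertible in $K_0$. By Theorem \ref{tstep} and induction on $d$, we may assume that $d=0$. There are three cases. In the first two we may assume that $U$ is affine, by Proposition \ref{pbasic}(2).

1. Let $K$ be algebraically closed. Any two points of an irreducible component of $U_b$ lie in the image of a regular curve $C$. The degree zero part of $\pic(\bar C,\partial)$ is the group of points of a generalized Jacobian, so it is divisible by $\ell$. Hence $r_\ell(U_b)$ is at most the number of irreducible components of $U_b$, which is bounded in a family.

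2. Let $K=\re$. The closed points with residue field $\co$ generate a subgroup of the image of $h_0(U_b\otimes\co)/\ell$, which is bounded by case 1.

Two real points in the same connected component of $U_b(\re)$ are joined by a semi-algebraic path. This path is a finite union of arcs, each of which lifts to a path in $C(\re)$ for the normalization $C$ of a curve in $U_b$. The difference of the ends of such an arc lies in the neutral component of the group of real points of the generalized Jacobian of $C$. This component is a connected commutative Lie group, so it is divisible. Hence the two points have the same class in $h_0(U_b)/\ell$. The number of connected components of $U_b(\re)$ is bounded in a family.

3. Let $K$ be finite. By Proposition \ref{pred} we may assume that $U=X\setminus Z$ for a toroidal family, and that $b\notin W$. Over $S\setminus W$ the scheme $X$ is smooth and projective, and $Z$ is a relative normal crossings divisor.

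We use the theorem of Schmidt and Spie\ss\ \cite{ssp}. It says that for a connected open subscheme of a smooth projective variety over a finite field, the reciprocity map from $h_0$ to the abelianized tame fundamental group is an isomorphism of finite groups on the parts of degree zero. Therefore
$$r_\ell(U_b)=\dim H^1(U_b,\ff_\ell)\le \dim H^0(U_{\bar b},\ff_\ell)+\dim H^1(U_{\bar b},\ff_\ell),$$
where $\bar b$ is a geometric point above $b$.

The higher direct images of $\ff_\ell$ under $U\to S\setminus W$ are locally constant over $\z[1/\ell]$, and their formation commutes with base change. So the right hand side is the same as for the geometric generic fibre. There it is bounded independently of $\ell$, since the fundamental group of a smooth connected variety over an algebraically closed field has a topologically finitely generated maximal quotient of order prime to the characteristic.
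\end{proof}

\subsection{Chow groups; rationally connected varieties}\label{schow}

For a proper $K$-variety $X$ and $j\ge 0$ we put
$$A_0(X,K_j^M)=\operatorname{Coker}\Big(\bigoplus_{x\in X_{(1)}}K^M_{j+1}(K(x))\to\bigoplus_{x\in X_{(0)}}K_j^M(K(x))\Big),$$
as in \cite{ro}. For $j=0$ this is $CH_0(X)$. We denote the kernel of the degree map on $CH_0(X)$ by $CH_0(X)^0$.

\begin{coro}\label{cchow}
Let $K$ be a $d$-local field, and let $n>0$ be invertible in $K_0$.

1. The group $CH_0(X)/n$ is finite for every $K$-variety $X$.

2. Let $X\subset\pp^N_K$ be defined by equations of degree at most $\delta$. Then $A_0(X,K^M_j)/n$ has order at most $n^c$, where $c$ depends only on $N,\delta,j$, and $d$.

3. For $j=0$ the bound of assertion 2 also holds over every algebraic extension of $K$.

4. Let $\operatorname{char}K=0$, and let $X$ be smooth, projective, and geometrically rationally connected. Then the elements of $CH_0(X)^0$ whose order is invertible in $K_0$ form a finite group. If $X$ is Fano, the order of this group is bounded in terms of $d$ and $\dim X$. If $\operatorname{char}K_0=0$, this group is the whole of $CH_0(X)^0$.
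\end{coro}
\begin{proof}
1. The variety $X$ is a fibre of a family, and $CH_0(X)$ is a quotient of $h_0(X)$.

2. Send a closed point $(x,a_1,\dots,a_j)$ of $X\times\gm^j$ to the norm of the symbol $\{a_1,\dots,a_j\}$ in $K^M_j(K(x))$. This defines a surjection from zero-cycles on $X\times\gm^j$ onto $A_0(X,K_j^M)$.

Let $(\psi,g_1,\dots,g_j):C\to X\times\gm^j$ and $f$ give a defining relation of $h_0$. The symbol $\{f,g_1,\dots,g_j\}$ has no residues at infinity, since $f=1$ there. Its boundary, pushed forward along the extension $\bar C\to X$ of $\psi$, is the image of our relation. Proper push-forwards commute with boundaries \cite{ro}. Hence $A_0(X,K^M_j)$ is a quotient of $h_0(X\times\gm^j)$. All the varieties $X\times\gm^j$ in question are fibres of one family, so Theorem \ref{tmain} applies.

3. Over an algebraic extension, $CH_0(X)/n$ is the filtered colimit of the corresponding groups over the finite subextensions that contain the coefficients of the equations. Each of these groups has order at most $n^c$.

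4. By the argument of Bloch and Srinivas \cite{bs}, there is an $M>0$ such that
$$M\Delta_X=X\times\zeta+\Gamma$$
in the Chow group of $X\times X$. Here $\zeta$ is a zero-cycle, and $\Gamma$ is supported on $D\times X$ for a closed $D\subsetneq X$. Zero-cycles can be moved off $D$, so $M$ annihilates $CH_0(X)^0$. Let $n$ be the largest divisor of $M$ that is invertible in $K_0$. The group in question is isomorphic to $CH_0(X)^0/n$, which embeds into $CH_0(X)/n$. This gives the first and the last claims.

Smooth Fano varieties of a given dimension are rationally connected, and a fixed multiple of the anticanonical class embeds them with bounded degree \cite{kmm}. So they are fibres of a smooth projective morphism with Fano fibres, whose base has finite type over $\q$. A decomposition of the diagonal over a generic point of the base spreads out to an open subscheme. By noetherian induction, a single $M$ works for all fibres. Now apply assertion 2.
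\end{proof}

\section{Supplements}\label{ssupl}

We show in \S\ref{ssharp} that two of our restrictions cannot be dropped. In \S\ref{sother} we record what the argument gives for other residue fields.

\subsection{On the hypotheses}\label{ssharp}

\begin{rema}
1. One cannot allow arbitrary $n$. For the Tate curve $E$ with parameter $t$ over $K=\ff_p((t))$ we have $CH_0(E)^0=K^*/t^{\z}$, and this group is infinite modulo $p$. Over the finite extensions $K$ of $\q_p$ the corresponding groups are finite modulo $p$, but their orders are unbounded.

2. There is no analogue of Corollary \ref{cchow} for cycles of positive dimension, even for $d=0$. Schoen \cite{scho} constructed smooth projective complex threefolds whose groups of one-cycles are infinite modulo $\ell$.
\end{rema}

\subsection{Arbitrary residue fields}\label{sother}

\begin{pr}
Let $R$ be an excellent henselian dvr with fraction field $K$ and residue field $k$, and let $\ell$ be invertible in $k$. If $h_0(T)/\ell$ is finite for all $k$-varieties $T$, then $h_0(U)/\ell$ is finite for all $K$-varieties $U$.
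\end{pr}
\begin{proof}
By Proposition \ref{pbasic}(1), the hypothesis also holds for the finite extensions of $k$. So (\ref{ebound}) gives finiteness for the fibres of toroidal families at $O_L$-points, for all finite $L/K$. The induction in the proof of Proposition \ref{pred}, with $q=\ell$, now gives finiteness for the fibres of all families.
\end{proof}

In particular, finiteness modulo $p$ over $\q_p((t_1))\dots((t_d))$ would follow from finiteness of $h_0/p$ for all varieties over $\q_p$. Our method does not reach the latter statement, because Lemma \ref{lrig} and the choice $q=\ell$ both require $\ell$ to be invertible in the residue field.

\end{document}
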